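\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bd}{\mathbf d}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ave}[1]{\Big\langle #1\Big\rangle}

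\begin{document}

\title[Discrete moments and matrix integrals]{Discrete moments of derivatives of $L$-functions in $\fq[t]$ and matrix integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the mean of $|L'(\rho,\chi)|^{2k}$, where $\chi$ runs over the short interval characters of $\fq[t]$ of large conductor and $\rho$ runs over the zeros of $L(s,\chi)$. For each positive integer $k$, and each fixed $q$ that is large in terms of $k$, we obtain a polynomial main term with a power-saving error. The leading coefficient is an Euler product times a constant coming from an integral over the unitary group. This proves, for such $k$ and $q$, the function field form of the conjecture of Hughes, Keating and O'Connell, and also that of Hughes on values near the zeros.
\end{abstract}

\maketitle

\section{Introduction}

Our aim is to average the derivative of an $L$-function over its own zeros, in the family over $\fq(t)$ that stands in for the Riemann zeta function, and to show that random matrix theory predicts the answer correctly when $q$ is held fixed.

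\subsection{Classical theory}
Let $J_k(T)$ be the mean of $|\zeta'(\rho)|^{2k}$ over the zeros with $0<\operatorname{Im}\rho\le T$. Gonek \cite{Go2} and Hejhal \cite{He} predicted its order of magnitude. Hughes, Keating and O'Connell \cite{HKO} then conjectured that, for $k>-3/2$,
\begin{equation}\label{HKOconj}
J_k(T)\sim a(k)\frac{\mathsf G(k+2)^2}{\mathsf G(2k+3)}(\log T)^{k(k+2)} .
\end{equation}
Here $\mathsf G$ is the Barnes function and $a(k)$ is the Euler product from the conjecture for the $2k$-th moment of $\zeta$.

Among positive integers, \eqref{HKOconj} is known only for $k=1$, by work of Gonek \cite{Go1} under the Riemann Hypothesis. Conditionally, the order of magnitude was found by Ng \cite{Ng} for $k=2$, and in general it follows from the lower bound of Milinovich and Ng \cite{MN} and the upper bound of Kirila \cite{Ki}. Conrey and Snaith \cite{CS} derived lower order terms for $k=1,2$ from the ratios conjecture \cite{CFZ}. Hughes \cite{Hu} made a companion conjecture for the moments of $\zeta$ a bounded number of mean spacings away from a zero.

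\subsection{Discrete moments in $\fq[t]$}
Let $\mathcal F_N$ be the set of functions $\chi(f)=\chi_0(t^{\deg f}f(1/t))$ on monic polynomials, where $\chi_0$ is a primitive even Dirichlet character modulo $t^{N+2}$. These $q^N(q-1)$ \emph{short interval characters} are the analogues of $n\mapsto n^{iT}$. We write $\langle\cdot\rangle$ for the mean over $\mathcal F_N$. By Weil's theorem,
\[
L(s,\chi)=\sum_{f\text{ monic}}\chi(f)q^{-s\deg f}=Z_{\Theta_\chi}(q^{1/2-s}),\qquad Z_U(z):=\det(1-zU),
\]
with $\Theta_\chi\in U(N)$. Sums over $\rho$ run over the $N$ zeros in one period, with multiplicity. Put
\[
a_k=\prod_{\fp}\Big(1-\frac1{|\fp|}\Big)^{k^2}\sum_{j\ge0}\binom{k+j-1}{j}^2|\fp|^{-j},
\]
where $\fp$ runs over monic irreducibles and $|\fp|=q^{\deg\fp}$. Our principal result is the following.

\begin{theorem}\label{main}
For every integer $k\ge1$ there is $q_0(k)$ such that, for each fixed prime power $q\ge q_0(k)$, as $N\to\infty$,
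\[
\ave{\sum_\rho|L'(\rho,\chi)|^{2k}}=(\log q)^{2k}Q_k(N)+O\big(Nq^{-N/(400k)}\big).
\]
Here $Q_k$ is a polynomial of degree $(k+1)^2$, depending on $q$, with leading coefficient $a_k\mathsf G(k+2)^2/\mathsf G(2k+3)$.
\end{theorem}

For example, the first case that is open over the integers reads
\[
\ave{\frac1N\sum_\rho|L'(\rho,\chi)|^4}\sim\frac{1-1/q}{8640}(\log q)^4N^8 .
\]
There is no condition on the characteristic. The method does not reach small $q$ or non-integral $k$.

We also obtain the analogue of Hughes' conjecture. Let $\theta_1,\dots,\theta_N$ denote the eigenvalues of $U$, and $dU$ the Haar probability measure.

\begin{theorem}\label{shifted}
For fixed $q\ge q_0(k)$, uniformly for real $\alpha$ in a bounded set,
\begin{multline*}
\ave{\frac1N\sum_\rho\Big|L\Big(\rho+\frac{2\pi i\alpha}{N\log q},\chi\Big)\Big|^{2k}}\\
=a_k\int_{U(N)}\frac1N\sum_{l=1}^N\big|Z_U(e^{-2\pi i\alpha/N}\bar\theta_l)\big|^{2k}dU+O(N^{k^2-1}).
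\end{multline*}
\end{theorem}

\subsection{Matrix integrals}
A sum over zeros involves a logarithmic derivative, so we need an average with one denominator. Let $x=(x_1,\dots,x_k)$ and $y=(y_1,\dots,y_{k+1})$. Expand
\[
\prod_iZ_U(x_i)\prod_jZ_{\bar U}(y_j)\Big/Z_{\bar U}(v)
\]
in powers of $v$, and let $\Pi(U;x,y,v)$ be the part that is invariant under $U\mapsto e^{i\phi}U$. It is a polynomial in $x,y,v$. Set
\[
M_N(x,y,v)=\langle\Pi(\Theta_\chi;x,y,v)\rangle,\qquad \mathcal Z(x,y,v)=\frac{\prod_i(1-x_iv)}{\prod_{i,j}(1-x_iy_j)} .
\]
For index sets $S,T$ of equal size write $x_S=\prod_{i\in S}x_i$ and $y_T=\prod_{j\in T}y_j$. A superscript $S,T$ on a function means that the $x_i$, $i\in S$, are exchanged with the $1/y_j$, $j\in T$. The ratios formula for the unitary group \cite{CFS,BG} gives, for large $N$,
\begin{equation}\label{CUE}
\int_{U(N)}\Pi(U;x,y,v)\,dU=\sum_{|S|=|T|}(x_Sy_T)^N\mathcal Z^{S,T}.
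\end{equation}

The arithmetic counterpart of $\mathcal Z$ is the sum over monic polynomials
\begin{equation}\label{diag}
\mathcal D(x,y,v)=\sum_{f_1\cdots f_k=hg_1\cdots g_{k+1}}\mu(h)v^{\deg h}\prod_i(x_i/q)^{\deg f_i}\prod_jy_j^{\deg g_j}.
\end{equation}
When the variables have modulus less than $2$ and $q$ is large, its Euler factor at a prime of degree $d$ is
\[
1+q^{-d}\sum_ix_i^d\Big(\sum_jy_j^d-v^d\Big)+O_k(16^dq^{-2d}).
\]
Hence $\mathcal D=\mathcal A\mathcal Z$ with $\mathcal A$ holomorphic on that polydisc. At the point where all variables are $1$, the factors belonging to $y_{k+1}$ and $v$ cancel and $\mathcal A=a_k$.

\begin{theorem}\label{ratio}
Let $\Omega$ be the region where all variables have modulus in $(\frac12,2)$. For fixed $q\ge q_0(k)$, locally uniformly on $\Omega$,
\[
M_N=\sum_{|S|=|T|}(x_Sy_T)^N\mathcal D^{S,T}+O\big(q^{-N/(400k)}\big),
\]
and the sum is holomorphic on $\Omega$.
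\end{theorem}

\subsection{Earlier work and the method}
For fixed $N$ and $q\to\infty$, averages over $\mathcal F_N$ become matrix integrals by a theorem of Katz \cite{Ka}. For fixed $q$, Sawin \cite{Sa1} showed that the moment conjecture for $\mathcal F_N$ would follow from a cohomological hypothesis, which we do not assume. The closest results known to us for fixed large $q$ concern quadratic characters: the moments were evaluated in \cite{BDPW,MPPRW}, and Wang \cite{Wa} treated ratios at a distance from the critical line.

Following Hast and Matei \cite{HM} and Sawin \cite{Sa2}, we begin with the singular locus of the variety behind each coefficient of $M_N$. This locus is too large to discard, so we study the complex that it carries, which lives over configurations of $N$ points on the line (\S\ref{sec2}, \S\ref{sec3}). Letting points escape to infinity gives an approximate linear recurrence in $N$ (\S\ref{sec4}). This step is a geometric relative of the Koszul complex of Ellenberg, Venkatesh and Westerland \cite{EVW}. The recurrence permits some exponentials that do not occur in \eqref{CUE}, and we exclude them in \S\ref{sec5}. The remaining terms are identified in \S\ref{sec6} by the functional equation, as in \cite[Lemma 4.1]{KRRR} and \cite{Sa1}.

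\section{The coefficients as traces of Frobenius}\label{sec2}

Throughout, $C$ denotes constants depending only on $k$, while $O$-constants may also depend on $q$. Let $p$ be the characteristic, fix $\ell\ne p$, and identify $\Ql$ with $\mathbb C$. Functors on sheaves are derived, cohomology is geometric, and $\tr$ of a complex is the alternating trace of Frobenius. The \emph{size} of a complex is the number of Frobenius eigenvalues left after cancelling between even and odd degrees.

\subsection{An expression for the coefficients}
A \emph{degree vector} is a tuple $\bd=(a;b;r)$ of non-negative integers, $a\in\mathbb Z^k$, $b\in\mathbb Z^{k+1}$, with
\[
n:=\sum a_i=\sum b_j+r .
\]
Put $w^\bd=x^ay^bv^r$, so that $M_N=\sum M_N(\bd)w^\bd$. Let $Y_\bd=\A^{2n}$ be the space of monic polynomials $f_i,g_j,h$ of degrees $a_i,b_j,r$, and write
\[
F=f_1\cdots f_k,\qquad G=hg_1\cdots g_{k+1},\qquad W=\res(PF/G).
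\]
Here $P$ is a further polynomial and $\res$ is the coefficient of $t^{-1}$ at infinity, that is, the sum of the finite residues.

Fix a non-trivial additive character $\psi$. By orthogonality, both $\sum_{\chi\in\mathcal F_N}\chi(F)\bar\chi(G)$ and $\sum_{\deg P=N}\psi(W)$ equal
\begin{equation}\label{orth}
q^{N+1}\mathbf 1_{\deg(F-G)<n-N-1}-q^N\mathbf 1_{\deg(F-G)<n-N}.
\end{equation}
Therefore
\begin{equation}\label{coef}
q^N(q-1)M_N(\bd)=q^{-n}\sum_{\deg P=N}\ \sum_{(f,g,h)\in Y_\bd(\fq)}\mu(h)\psi(W).
\end{equation}
Let $\tilde Y_\bd\to Y_\bd$ be the finite cover that orders the roots of $h$. Let $\cM$ be the part of the direct image of $\Ql$ on which $\fS_r$ acts by the sign. Its trace function is $(-1)^r\mu(h)$.

\subsection{Review of nearby cycles}
Let $X\to Y_\bd$ be smooth of relative dimension $D$, let $\tilde X$ be its pullback to $\tilde Y_\bd$, and let $W$ be a function on $X$. On $X\times\Gm$, with coordinate $\tau$ on $\Gm$, put
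\[
\cL_W=\cM\otimes\cL_\psi(W/\tau)[2n](n).
\]
Let $\Psi_W$ be its complex of nearby cycles at $\tau=0$, and let
\[
\cV_W=(j_*\cL_W)|_{\tau=0},\qquad j:X\times\Gm\to X\times\A^1.
\]
Thus $\cV_W$ is the cohomology of the inertia group with values in $\Psi_W$. We use the following facts.

\begin{enumerate}
\item[(N1)] Both constructions commute with smooth pullback and proper direct image. In particular they can be computed with constant coefficients on $\tilde X$, by taking sign parts.
\item[(N2)] $\Psi_W[D]$ is perverse \cite[4.5]{Il}, and $\cV_W[D]$ lies in perverse degrees $0,1$ \cite[4.1.3, 4.1.10]{BBD}.
\item[(N3)] On a product, $\Psi_{W_1+W_2}=\Psi_{W_1}\boxtimes\Psi_{W_2}$ \cite[4.7]{Il}.
\item[(N4)] With constant coefficients, $\Psi_W$ vanishes where $dW\neq0$. Indeed the extension by zero of $\cL_\psi(z/\tau)$ is universally locally acyclic over the $\tau$-line \cite[1.3.1.2]{La}. Moreover $\cV_W$ vanishes where $W\ne0$, since there $\tau/W$ is a coordinate and the ramification is totally wild.
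\item[(N5)] On $\A^{2s}$, the nearby cycles of $\cL_\psi(\sum\alpha_l\beta_l/\tau)[2s](s)$ are the skyscraper $\Ql$ at the origin, with trivial Galois action.
\end{enumerate}
For (N5) we may take $s=1$. Extend by zero to $\beta\in\PP^1$. The acyclicity in (N4) shows that the nearby cycles vanish off the origin, including at $\beta=\infty$, and the proper direct image to the $\alpha$-line computes them.

We also use three standard principles.
\begin{enumerate}
\item[(S1)] If $\Gm$ acts on an affine space with positive weights and $\cK$ is equivariant, then $R\Gamma(\cK)$ is the stalk of $\cK$ at $0$ and $R\Gamma_c(\cK)$ is the costalk; see \cite{Br}.
\item[(S2)] If $\cK$ lies in perverse degrees $\le0$ and $Z$ is locally closed, then $H^i_c(Z,\cK)=0$ for $i>\dim Z$.
\item[(S3)] Let $Z$ be smooth and irreducible, with $\cK[\dim Z]$ in perverse degrees $\ge0$. The local cohomology of $\cK$ along a closed set of codimension $c$ vanishes in degrees $<c$. Hence, if $\cH^0\cK$ is generically $\Ql$, it is a subsheaf of $\Ql$. If its stalks are also non-zero outside codimension $2$, it equals $\Ql$.
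\end{enumerate}

\subsection{The singular points}
Let $\cP_N=\A^N$ be the space of monic $P$ of degree $N$. From now on $X=\cP_N\times Y_\bd$ and $W=\res(PF/G)$. Let $e(P)$ be the degree of $P$ minus the number of its distinct roots. The second part of the next lemma adapts Sawin's use of the logarithmic derivative \cite{Sa2}.

\begin{lemma}\label{sing}
At a singular point of the hypersurface $W=0$ in $\tilde X$, every $f_i$ and $g_j$ divides $P$, and every root of $h$ is a root of $P$. So the support of $\cV_W$ is finite over $\cP_N$. If $1\le E\le N/(2k)$, the singular points with $F\ne G$ and $e(P)\le E$ form a set of dimension less than $N-E$.
\end{lemma}

\begin{proof}
The vanishing of $W$ and of its derivatives in $P$ says that $F/G=1+O(t^{-N-2})$. The derivative of $W$ along a variation $\delta f$ of a factor $f$ of $F$ or $G$ is then $\pm\res(P\,\delta f/f)$. This vanishes for all $\delta f$ exactly when $f\mid P$.

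Suppose $F\ne G$ and $e(P)\le E$. Write $F/G=\prod(1-z_i/t)^{p^jm_i}$ over the distinct roots of $P$, with some $m_i$ prime to $p$. The multiple roots of $P$ have total multiplicity at most $2E$, and $F\mid P^k$. If $p^j>k$, every zero of $F/G$ is a multiple root of $P$. Then $F/G$ has degree at most $2kE\le N$, and cannot take the value $1$ to order $N+2$. So $p^j\le k$, and
\begin{equation}\label{root}
\prod(1-z_i/t)^{m_i}=1+O(t^{-2E-1}).
\end{equation}
Logarithmic differentiation gives $\sum m_iz_i^l=0$ for $0\le l\le 2E$. By the Vandermonde determinant, more than $2E$ of the $m_i$ are prime to $p$. Up to a common unit, the columns of the Jacobian matrix of the $2E$ equations \eqref{root} are the truncations of $m_i/(t-z_i)$. So the Jacobian has rank $2E>E$.
\end{proof}

\subsection{The complexes $A_N(\bd)$}
Define $A_N(\bd)=R\Gamma_c(X,\cV_W)$. By Lemma~\ref{sing} it vanishes unless $n\le kN$. Let $\cW$ be the direct image of $\cV_W$ on $\cP_N$, and $\cW_0$ its stalk at $P=t^N$.

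\begin{proposition}\label{basic}
\begin{enumerate}
\item[(i)] $\tr A_N(\bd)=(-1)^r(1-q)q^NM_N(\bd)$.
\item[(ii)] $H^i(A_N(\bd))$ has weights $\le i+1$, and vanishes for $i>2N+1$.
\item[(iii)] $H^i(\cW_0)$ is dual to $H^{2N+1-i}(A_N(\bd))(N+1)$.
\item[(iv)] $A_N(\bd)$ has size at most $C^{N+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gm$ scale all roots, and act on $\tau$ with weight $N+1$. Then $j_*\cL_W$ is equivariant and has zero costalk at the origin. By (S1) its compactly supported cohomology vanishes, so
\[
A_N(\bd)=R\Gamma_c(X\times\Gm,\cL_W)[1].
\]
Now (i) follows from \eqref{coef}, and (ii) from Deligne's theorem \cite{De} together with (N2), (S2) and Lemma~\ref{sing}. By (S1) again, $\cW_0=R\Gamma(X\times\Gm,\cL_W)$, and (iii) is Poincar\'e duality on $\tilde X\times\Gm$.

For (iv), when $r\ge1$, write $\mu(h)$ as the Ramanujan sum $\sum\psi(\res(h_1/h))$ over the solutions of $h_1h_2=1+hh_3$ with $\deg h_i<r$. Here $\res(h_1/h)$ is just a coefficient of $h_1$. Insert this and \eqref{orth} in \eqref{coef}, and detect each equation by an additive character. Over every extension of $\fq$, this writes the trace as a difference of two complete exponential sums, up to powers of the field size. Each has a phase of degree $D\le k+3$ in $m\le C(N+1)$ variables. By Bombieri \cite{Bo}, the $L$-function of such a sum has at most $(4D+5)^m$ zeros and poles. (A low-degree parametrization serves a similar purpose in \cite{GWX}.)
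\end{proof}

\section{The local structure}\label{sec3}

\subsection{A universal model}
Let $\cE_\bd$ be the vector bundle over $Y_\bd$ of residue classes $R$ modulo $G$, with the function $\res(RF/G)$. Write $\Psi^u$ and $\cV^u$ for the associated complexes. Since the function is linear in $R$, the complex $\cV^u$ is equivariant under scaling of $R$.

As in Lemma~\ref{sing}, at a critical point we have $F=G$, each $f_i$ and $g_j$ divides $R$, and $R$ vanishes at all roots of $G$. The critical locus therefore has dimension at most $n$. By (N2),
\begin{equation}\label{degrees}
\Psi^u\text{ lies in degrees }[0,n],\qquad \cV^u\text{ lies in degrees }[0,n+1].
\end{equation}

Suppose $\bd=\sum\bd_\nu$, and consider the open subset of $\prod\cE_{\bd_\nu}$ where the products $F_\nu G_\nu$ are pairwise coprime. It has an \'etale map to $\cE_\bd$: multiply the polynomials, and define $R$ by
\[
R_\nu\equiv R\prod_{\nu'\ne\nu}F_{\nu'}/G_{\nu'}\pmod{G_\nu}.
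\]
Summing residues gives $\res(RF/G)=\sum\res(R_\nu F_\nu/G_\nu)$. Also $\cM$ pulls back to $\boxtimes\cM$. So on this open set (N3) gives
\begin{equation}\label{factor}
\Psi^u_\bd=\boxtimes_\nu\Psi^u_{\bd_\nu}.
\end{equation}
Exchanging two adjacent factors introduces the sign $(-1)^{r_\nu r_{\nu'}}$, coming from $\cM$.

\subsection{Simple roots}
A \emph{type} is a degree vector $\bc$ with all $a_i,b_j\in\{0,1\}$; the zero vector is allowed. A type is \emph{even} or \emph{odd} according to the parity of $r$. There are at most $\kappa:=2^{2k+1}$ types.

\begin{lemma}\label{simple}
Let $\bc$ be a type and $s=\sum a_i$. On the locus in $\cE_\bc$ where $F=G=(t-z)^s$ and $R$ is $t-z$ times a unit, $\Psi^u$ is the constant sheaf $\Ql$, with trivial Galois action.
\end{lemma}

\begin{proof}
On $\tilde\cE_\bc$ write $F=\prod_{l\le s}(t-\xi_l)$ and $G=\prod_{l\le s}(t-\eta_l)$. Telescoping gives $\res(RF/G)=\sum\alpha_l\beta_l$, where
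\begin{equation}\label{ab}
\alpha_l=\eta_l-\xi_l,\qquad\beta_l=\res\Big(\frac R{t-\eta_l}\prod_{l'<l}\frac{t-\xi_{l'}}{t-\eta_{l'}}\Big).
\end{equation}
When $\alpha=0$ we have $\beta_l=R(\eta_l)$. Hence $(\alpha,\beta)$ is a smooth map along our locus: for $s\ge2$ because $R'(z)\neq0$, and for $s=1$ because $\beta_1=R$. By (N5) the nearby cycles on $\tilde\cE_\bc$ are $\Ql$ there.

It remains to see that $\fS_r$ acts by the sign. In the quotient by a transposition, two linear factors of $h$ become one quadratic factor. Our points are not critical in that quotient, since $(t-z)^2\nmid R$. So the transposition has no invariants.
\end{proof}

For monic $P$, let $\Gamma_\bd(P)$ be the finite set of points of $Y_\bd$ with $F=G$ and all $f_i,g_j$ dividing $P$. At such a point $G\mid P^k$. Given a unit $U$ modulo $P^k$, put
\[
\Phi_\bd(P,U)=\bigoplus_{(f,g,h)\in\Gamma_\bd(P)}\cV^u_{(PU,f,g,h)}.
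\]
For a family of pairs $(P,U)$ this denotes a complex on the base: pull $\cV^u$ back to the finite cover $\Gamma_\bd$, and take the direct image. Its formation commutes with base change. It is unchanged when $U$ is multiplied by an invertible function on the base.

\begin{lemma}\label{split}
Suppose that in a family $P=P_0\prod_{i\in I}(t-z_i)$, where the $z_i$ are simple roots of $P$. Then
\[
\Phi_\bd(P,U)=\bigoplus_{(\bc_i)_{i\in I}}\Phi_{\bd-\sum\bc_i}\Big(P_0,\ U\prod_{i\in I}(t-z_i)\Big),
\]
the sum being over assignments of types. A permutation of $I$ acts on the right by permuting the summands, with the sign of the permutation induced on the roots of odd type.
\end{lemma}

\begin{proof}
The multiplicities of $z_i$ in $f,g,h$ form a type $\bc_i$, which is locally constant on $\Gamma_\bd$. Use \eqref{factor} with one factor for $P_0$ and one for each $z_i$. On $\Gamma_\bd$ we have $F_\nu=G_\nu$, so every $R_\nu$ is the class of $PU$. Apply Lemma~\ref{simple} and take inertia cohomology.
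\end{proof}

\subsection{Back to the complexes $A_N(\bd)$}

\begin{lemma}\label{compare}
Let $1\le E\le N/(2k)$. At points of $\Gamma_\bd(P)$ with $e(P)\le E$, the complex $\cV_W$ is the pullback of $\cV^u$ under $P\mapsto P\bmod G$. Consequently
\[
A^\circ_N(\bd):=R\Gamma_c\big(\{P\in\cP_N:e(P)\le E\},\Phi_\bd(P,1)\big)
\]
has the same cohomology as $A_N(\bd)$ in degrees $\ge2N-E+2$.
\end{lemma}

\begin{proof}
There is a base change map from the pullback of $\cV^u$ to $\cV_W$, and we check locally on $\tilde X$ that it is an isomorphism. Factor as in \eqref{factor}, with one factor $\cE_{\bd'}$ for all the multiple roots of $P$ and one for each simple root. Together with \eqref{ab}, this gives maps
\[
\tilde X\to\tilde\cE_\bd\to\tilde\cE_{\bd'}\times\A^{2s}
\]
on \'etale neighbourhoods, and $W$ is pulled back from the last space. The second map is smooth, so it suffices to show that the composite is smooth.

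The coordinates $f',g',h',\alpha$ can be varied freely. If we hold them fixed, the remaining components are $R'=P\bmod G'$ and $\beta_l=P(\eta_l)$. Varying $P$ moves $R'$ arbitrarily, because $\deg G'\le2kE\le N$. Varying $\eta$ then moves $\beta$ arbitrarily, because these roots of $P$ are simple. This proves the first claim.

By Lemma~\ref{sing}, the rest of the support of $\cV_W$ has dimension less than $N-E$. By (N2) and (S2), its locally closed pieces have compactly supported cohomology in degrees $\le2N-E$. The second claim follows by excision.
\end{proof}

\section{A recurrence in $N$}\label{sec4}

Put $\mathbf M(u)=\sum_{N\ge0}M_Nu^N$ and $\lambda=q^{1/(400k)}$. This section proves the following.

\begin{proposition}\label{rec}
For $q\ge q_0(k)$, the power series
\[
\mathbf M(u)\prod_{\bc\text{ an even type}}(1-uw^\bc)
\]
converges when $|u|<2\lambda$ and all other variables have modulus less than $2$.
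\end{proposition}

We build a complex whose trace expresses a recurrence, and then show that it has no cohomology in high degrees.

\subsection{Configurations on the projective line}
Let $\bar\cT_m$ be the toric variety covered by the following affine spaces. For each sequence $i_1,\dots,i_s$ of distinct indices in $\{1,\dots,m\}$, the coordinates are
\[
\epsilon_1=z_{i_2}/z_{i_1},\ \dots,\ \epsilon_{s-1}=z_{i_s}/z_{i_{s-1}},\ \epsilon_s=1/z_{i_s},
\]
together with the remaining $z_i$. Its fan subdivides the orthants, so there is a proper map $\varpi:\bar\cT_m\to(\PP^1)^m$ which is an isomorphism over $\A^m$. In a chart, the complement of $\A^m$ is $\epsilon_1\cdots\epsilon_s=0$. A point whose infinite coordinates are indexed by $I$ lies in a chart with $\{i_1,\dots,i_s\}=I$.

Let $\cT_m$ be the open subset where $z_i/z_{i'}\ne1$ for any two distinct indices $i,i'\in I$. In this section $j$ denotes the inclusion of the finite part in any of these spaces.

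Let $\iota$ be the inclusion in $\A^m$ of the set of tuples with distinct entries, and put $\cQ_m=j_*\iota_!\Ql$ on $(\PP^1)^m$. Then
\begin{equation}\label{push}
\cQ_m=\varpi_!\big(j_*\Ql|_{\cT_m^0}\big),
\end{equation}
where $\cT^0_m\subset\cT_m$ is the set on which the finite coordinates are distinct. Indeed, the closure of a diagonal through a point of $\bar\cT_m$ has an equation involving none of the $\epsilon_l$ that vanish there. By the K\"unneth formula, $j_*\iota_!\Ql$ on $\bar\cT_m$ vanishes on these closures, whose complement is $\cT_m^0$.

By Getzler \cite{Ge} and Petersen \cite{Pe}, $\iota_!\Ql$ has an $\fS_m$-equivariant resolution indexed by the set partitions $\sigma$ of $\{1,\dots,m\}$. The term for $\sigma$ sits in degree $m-\#\sigma$, and is a constant sheaf $L_\sigma$ on the diagonal $\A^{\#\sigma}$. Here $L_\sigma$ is the top reduced cohomology of the interval below $\sigma$ in the partition lattice. Frobenius and the permutations of singleton blocks act trivially on it. So $\cQ_m$ is filtered with pieces
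\begin{equation}\label{pieces}
L_\sigma\otimes\boxtimes_{B\in\sigma}\,(j_*\Ql)[1-|B|]\qquad\text{on }(\PP^1)^{\#\sigma}.
\end{equation}

Let $V$ be the vector space with the even types as basis, graded by degree vectors. Define
\[
B_s=\bigoplus_\bd B_s(\bd)=\big((\cQ_s)_{(\infty,\dots,\infty)}\otimes V^{\otimes s}\big)^{\fS_s}.
\]

\begin{lemma}\label{Bs}
The group $H^i(B_s)$ vanishes for $i>s$ and has weights $\le i+\kappa$. The sizes of the $B_s(\bd)$ add up to at most $C^s$. Moreover
\[
\mathbf B(u):=\sum_{s,\bd}\tr B_s(\bd)\,w^\bd u^s=\prod_{\fp\ne t}\Big(1+\sum_{\bc\text{ even}}(uw^\bc)^{\deg\fp}\Big)^{-1}.
\]
\end{lemma}

\begin{proof}
At infinity, a block $B$ in \eqref{pieces} contributes either degree $|B|-1$ and weight $0$, or degree $|B|$ and weight $2$. The weight exceeds the degree only for a singleton in degree $1$, and then by one. Such classes anticommute, so an invariant contains at most one of each type. This proves the first statement.

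By (S1), $R\Gamma((\PP^1)^m,\cQ_m)=R\Gamma(\A^m,\iota_!\Ql)$ vanishes for $m\ge2$. Tensor with $V^{\otimes m}$, take invariants, and stratify by the number of infinite coordinates. The trace formula gives
\[
\mathbf B(u)\prod_\fp\Big(1+\sum_{\bc\text{ even}}(uw^\bc)^{\deg\fp}\Big)=1+u\sum_{\bc\text{ even}}w^\bc ,
\]
which is the stated formula.

It holds over every extension of $\fq$. The number of $\fp\ne t$ of degree $d$ is a polynomial in $q$ whose coefficients have absolute sum at most $2$. So the traces are polynomials in $q$, and the sizes are majorized by the coefficients of $\prod_d(1-\kappa u^d)^{-2}$.
\end{proof}

\subsection{Letting simple roots go to infinity}
For the rest of the paper $N$ is large in terms of $k$, and
\[
E=\lfloor N/(40k)\rfloor .
\]
This same $E$ is used to define $A^\circ_{N-s}$ for all $s\le N/4$. Fix $\bd$. Let $\cT\subset\cT_N$ be the open set where the set $I$ of infinite coordinates has $|I|\le N/4$, and $P_0=\prod_{i\notin I}(t-z_i)$ has $e(P_0)\le E$. On its finite part we have the complex $\Phi=\Phi_\bd(\prod(t-z_i),1)$.

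Consider a neighbourhood of the stratum with a given $I$. By Lemma~\ref{split} and scaling invariance, $\Phi$ is there the restriction of
\begin{equation}\label{bar}
\bar\Phi=\bigoplus_{(\bc_i)_{i\in I}}\Phi_{\bd-\sum\bc_i}\Big(P_0,\ \prod_{i\in I}(1-t/z_i)\Big),
\end{equation}
which is defined across the boundary.

\begin{lemma}\label{product}
The natural map $\bar\Phi\otimes j_*\Ql\to j_*\Phi$ is an isomorphism along the stratum. The same holds on the subvariety through a point obtained by freezing the multiple roots.
\end{lemma}

\begin{proof}
Fix a point of the stratum, and let $P'$ be the product of the $t-z_i$ over the indices belonging to its multiple roots. By Lemma~\ref{split}, $\bar\Phi$ is locally a sum of complexes $\Phi_{\bd'}(P',U)$, where $U$ is the product of the other linear factors. So it is pulled back from the space $\mathcal J$ parametrizing the roots of $P'$ and a unit modulo $P'^k$.

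There are at least $3N/4-2E\ge k\deg P'$ finite simple roots $z_i$. The logarithmic derivatives $-1/(t-z_i)$ of $U$ therefore span the residues modulo $P'^k$. Hence the map to $\mathcal J\times\A^{|I|}$, with second component $(\epsilon_l)$, is smooth. Both claims follow from smooth base change and the K\"unneth formula.
\end{proof}

Only roots of even type will be allowed to reach infinity. Let $\Gamma$ be the reduced finite cover defining $\Phi$, and let $\bar\Gamma$ be the normalization of $\cT$ in $\Gamma$. Idempotents are integral, so the types of the infinite roots are well defined and locally constant on $\bar\Gamma$. Restrict $j_*\cV^u$ to the open subset where these types are all even, extend by zero, and let $\cK$ be the direct image on $\cT$.

In terms of \eqref{bar}, $\cK$ is obtained from $\bar\Phi\otimes j_*\Ql$ by setting each summand to zero wherever one of its roots of odd type is infinite. Put
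\[
K=R\Gamma_c(\cT,\cK)^{\fS_N}.
\]
On the stratum with a given $I$, the second argument in \eqref{bar} is $1$. Filtering by $s=|I|$ and using \eqref{push}, we get a spectral sequence of Frobenius modules
\begin{equation}\label{ss}
\bigoplus_{s\le N/4}\ \bigoplus_{\bd'+\bd''=\bd}H^*(A^\circ_{N-s}(\bd'))\otimes H^*(B_s(\bd''))\ \Longrightarrow\ H^*(K).
\end{equation}

\subsection{Vanishing in high degrees}

\begin{lemma}\label{vanish}
$H^i(K)=0$ for $i\ge1.9N$.
\end{lemma}

\begin{proof}
Stratify $\cT$ by the pattern of coincidences among the finite coordinates. Map each stratum to the positions of its multiple roots, a space of dimension at most $E$. We bound the cohomology of a fibre over a closed point, and then add $2E$.

On such a fibre $P'$ is fixed, and the other $m=N-\deg P'$ roots lie in $\mathcal C=\PP^1\setminus\{P'=0\}$. Choose a root $z_0$ of $P'$. Let $J$ be the group of units modulo $P'^k$ with value $1$ at $z_0$, and define
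\[
\phi:\mathcal C^m\to J,\qquad \phi(z)=\prod_i\frac{t-z_i}{z_0-z_i}.
\]
If $P'=1$ we take $J$ trivial. In all cases $\dim J\le2kE$.

By Lemmas~\ref{split} and~\ref{product} and by \eqref{push}, the $\fS_m$-invariant cohomology of the fibre is a sum, over assignments of types up to permutation, of terms
\[
R\Gamma_c(O',\ \phi^*\mathcal G\otimes\cQ_m)^{\pm}.
\]
Here $\mathcal G=\Phi_{\bd'}(P',\cdot)$ lies in degrees $\le2kE+1$, by \eqref{degrees}. The set $O\subset\mathcal C^m$ is where the roots of odd type are finite, and $O'\subset O$ is where at most $N/4$ roots are infinite. The superscript $\pm$ denotes the part that is symmetric in the roots of each even type and antisymmetric in those of each odd type.

A stratum of $O\setminus O'$ with $s>N/4$ infinite roots has dimension $m-s$, and $\cQ_m$ lies in degrees $\le s$ on it. So replacing $O'$ by $O$ affects only degrees $\le7N/4+2kE+2$.

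Let $\mathcal N=(\phi_!\,\cQ_m|_O)^\pm$. A character sheaf $\cL_\eta$ on $J$ pulls back to $\cL^{\boxtimes m}$, for a lisse sheaf $\cL$ of rank one on $\mathcal C$. We estimate the degrees of $R\Gamma_c(J,\mathcal N\otimes\cL_\eta)$ block by block, using \eqref{pieces}.
\begin{itemize}
\item A block with $|B|\ge2$ contributes at most $|B|+1\le3|B|/2$.
\item A singleton of even type contributes the ordinary cohomology of a sheaf on $\A^1$, so at most $1$.
\item A singleton of odd type contributes $R\Gamma_c(\mathcal C\setminus\infty,\cL)$, whose $H^2$ has dimension at most one. By antisymmetry, at most one singleton of each odd type contributes degree $2$.
\end{itemize}
The total is at most $3m/2+\kappa$, for every $\eta$. By Lemma~\ref{detect} below, $\mathcal N$ itself lies in degrees $\le3m/2+\kappa$. So $R\Gamma_c(J,\mathcal N\otimes\mathcal G)$ lies in degrees $\le3N/2+\kappa+6kE+1$. After adding $2E$, both bounds are less than $1.9N$.
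\end{proof}

\subsection{Proof of Proposition~\ref{rec}}
Fix a weight $\omega\ge2N-E/2$, and consider the parts of weight $\omega$ of the groups
\begin{equation}\label{true}
H^i(A_{N-s}(\bd'))\otimes H^{i'}(B_s(\bd'')),\qquad 0\le s\le N,\quad\bd'+\bd''=\bd .
\end{equation}
If such a part is non-zero, Proposition~\ref{basic} and Lemma~\ref{Bs} give
\[
2N-E+2<\omega-1-\kappa\le i+i'\le2N-s+1 .
\]
In particular $s\le N/4$. Also, whenever $i+i'\ge2N-E+2$ and $i'\le s\le N/4$, we have $i\ge2(N-s)-E+2$. In that range $A_{N-s}$ and $A^\circ_{N-s}$ are interchangeable, by Lemma~\ref{compare}.

It follows that the weight $\omega$ part of the first page of \eqref{ss} vanishes in total degree $2N-E+2$. Above that degree it consists exactly of the weight $\omega$ parts of \eqref{true}. No differential crosses the gap, and the abutment vanishes above it by Lemma~\ref{vanish}. So the alternating trace of Frobenius on the weight $\omega$ parts of \eqref{true} is zero.

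The eigenvalues that remain have modulus at most $q^{N-E/4}$, and after cancellation there are at most $C^N$ of them. Even types do not change the parity of $r$. So by Proposition~\ref{basic}(i), the coefficient of $u^Nw^\bd$ in $\mathbf B(u/q)\mathbf M(u)$ has modulus at most
\[
C^Nq^{-E/4}\le C^Nq^{-N/(200k)} .
\]
Only vectors with $n\le kN$ occur, and for these $|w^\bd|\le4^{kN}$. Hence $\mathbf B(u/q)\mathbf M(u)$ converges in the stated region when $q\ge q_0(k)$.

Finally, $1-uw^\bc=\prod_\fp(1-(uw^\bc/q)^{\deg\fp})$, and $|uw^\bc/q|\le q^{-3/4}$ in that region. So $\prod_{\bc\text{ even}}(1-uw^\bc)/\mathbf B(u/q)$ is an Euler product whose factors at $\fp\ne t$ are $1+O_k(|\fp|^{-3/2})$. It is therefore holomorphic there. \qed

\subsection{A lemma on characters}
For a connected commutative affine group $J$ over a finite field, each character $\eta$ of its group of points over a finite extension defines a sheaf $\cL_\eta$ through the Lang isogeny.

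\begin{lemma}\label{detect}
Let $\mathcal N$ be a bounded constructible complex on $J$, defined over a finite field, with $\cH^i\mathcal N\ne0$. Then $H_c^{i'}(J,\mathcal N\otimes\cL_\eta)\ne0$ for some $\eta$ and some $i'\ge i$.
\end{lemma}

\begin{proof}
We may take $i$ maximal. Suppose first that $\dim J=1$. The trace function of $\cH^i\mathcal N$ is non-zero over some extension. By the trace formula, $\cH^i\mathcal N\otimes\cL_\eta$ has non-zero cohomology for some $\eta$. Its $H^1_c$ and $H^2_c$ survive in the hypercohomology spectral sequence. If its $H^0_c$ is non-zero, it has sections with finite support, and then $H^0_c\ne0$ for every $\eta$. This group survives once $H^2_c(J,\cH^{i-1}\mathcal N\otimes\cL_\eta)=0$, which excludes only finitely many sheaves $\cL_\eta$.

In general, after a finite extension, choose a connected subgroup $J_1$ of dimension one. Apply the first case to a coset on which $\cH^i\mathcal N\ne0$, and extend the resulting character $\eta$ to $J$. The direct image with compact supports of $\mathcal N\otimes\cL_\eta$ on $J/J_1$ has a non-zero stalk in some degree $\ge i$. We conclude by induction on the dimension.
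\end{proof}

\section{The types with $r\ge2$}\label{sec5}

Proposition~\ref{rec} allows an exponential $w^{N\bc}$ for every even type, whereas \eqref{CUE} contains only those with $r=0$. For $0\le m\le k$ let $\bc_m$ be the type with
\[
w^{\bc_m}=x_1\cdots x_mv^m .
\]
In this section $m\ge2$ is even and $\bc=\bc_m$.

\begin{proposition}\label{extra}
For $q\ge q_0(k)$ and any fixed integer vector $\be$, we have $M_N(N\bc+\be)\to0$ as $N\to\infty$.
\end{proposition}

For given $\bd$, let $\Xi\subset\cP_N$ be the closure of the image of the exceptional set in Lemma~\ref{sing}. It is stable under scaling the roots, and $\dim\Xi<N-E$. By Lemma~\ref{compare}, $\cW=\Phi_\bd(P,1)$ on the set where $e(P)\le E$ and $P\notin\Xi$. By (N2), $\cW[N]$ lies in perverse degrees $\ge0$.

\subsection{Double roots}
We quote Katz's equidistribution theorem.

\begin{theorem}[{\cite[Theorem 1.2]{Ka}}]\label{katz}
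For fixed $N\ge3$, the conjugacy classes $\Theta_\chi$, $\chi\in\mathcal F_N$, become equidistributed in $PU(N)$ as $q\to\infty$.
\end{theorem}

Let $Z\subset\cE_{2\bc}$ be the locus where
\[
f_1=\dots=f_m=Q,\qquad h=Q^m,\qquad R=QU,
\]
with $Q$ monic quadratic and $U$ a unit modulo $Q^{m-1}$. It is smooth and irreducible of dimension $2m=n$. It is open in the critical locus, because a nearby $R$ has only one quadratic factor near $Q$. Let $Z_0\subset Z$ be the irreducible divisor where $Q$ has a double root.

\begin{lemma}\label{double}
On $Z_0$, the complex $\Psi^u$ lies in degrees $\ge1$.
\end{lemma}

\begin{proof}
By \eqref{factor} and Lemma~\ref{simple}, and since $m$ is even, $\Psi^u=\Ql$ on $Z\setminus Z_0$. By (S3), $\cH^0\Psi^u$ is a subsheaf of $\Ql$ on $Z$, so the set where its stalks are non-zero is open. Suppose that this set meets $Z_0$. Its complement then has codimension at least $2$. By (S3), $\cH^0\Psi^u=\Ql$ on all of $Z$, with trivial inertia action.

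Take a large $N$ and $\bd=N\bc$. Each $\Gamma_\bd(P)$ is a single point. By Lemma~\ref{split}, $\cH^0\cW$ is generically $\Ql$, and is non-zero at every $P\notin\Xi$ with $e(P)\le1$. By (S3) it equals $\Ql$ on all of $\cP_N$.

Proposition~\ref{basic}(iii) now gives $H^{2N+1}(A_N(\bd))=\Ql(-N-1)$, and all other cohomology groups have smaller weights. Hence $M_N(N\bc)\to1$ as the ground field runs through the extensions of $\fq$. By Theorem~\ref{katz}, however, the limit is
\[
\int_{U(N)}(\det U)^m\,\overline{\tr\operatorname{Sym}^{mN}U}\,dU .
\]
This integral is zero, since the two representations are irreducible and distinct.
\end{proof}

\subsection{Proof of Proposition~\ref{extra}}
Let $\bd=N\bc+\be$ and $D=\lfloor E/5\rfloor$. In the space $\A^N$ of ordered roots, consider the subspace
\[
z_1=z_2,\quad z_3=z_4,\quad\dots,\quad z_{8D-1}=z_{8D}.
\]
Its points with $e(P)\ge5D$ or $P\in\Xi$ form a closed cone of codimension at least $D$. So it contains a linear subspace $\Lambda$ of dimension $D$, over $\overline{\mathbb F}_q$, that meets this cone only at $0$. Let $\gamma:\Lambda\to\cP_N$ be the natural map.

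At a non-zero point of $\Lambda$ there are fewer than $D$ further coincidences. So $P$ has at least $2D$ roots of multiplicity exactly two. For any point of $\Gamma_\bd(P)$, the polynomials $P/f_i$ for $i\le m$, the $f_i$ for $i>m$, and the $g_j$ have degrees bounded in terms of $\be$. Apply \eqref{factor} with one factor for each distinct root. For large $N$, at least $D$ of the factors are at points of $Z_0$. By Lemma~\ref{double} and \eqref{degrees}, $\gamma^*\cW$ lies in degrees $\ge D$ on $\Lambda\setminus0$.

The graph of $\gamma$ is cut out in $\Lambda\times\cP_N$ by $N$ equations. Restriction to a hypersurface lowers perverse degrees by at most one \cite[4.1.10]{BBD}. So $\gamma^*\cW[D]$ lies in perverse degrees $\ge0$, and the costalk of $\gamma^*\cW$ at $0$ lies in degrees $\ge D$. The localization triangle at $0$ now shows that $\cW_0$ lies in degrees $\ge D$.

By Proposition~\ref{basic}, all weights of $A_N(\bd)$ are at most $2N+2-D$. Hence $|M_N(\bd)|\le C^Nq^{-D/2}$, which tends to zero for $q\ge q_0(k)$. \qed

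\section{Evaluation of the moments}\label{sec6}

\subsection{Proof of Theorem~\ref{ratio}}
On $\Omega$ we have $4^{-k}<|w^\bc|<4^k$ for every type, and we may assume $\lambda>2\cdot4^k$. Apply Cauchy's formula to $\mathbf M(u)$ and move the contour to $|u|=\lambda$. By Proposition~\ref{rec}, locally uniformly on $\Omega$,
\begin{equation}\label{flat}
M_N=M_N^\flat+O(\lambda^{-N}).
\end{equation}
Here $-M_N^\flat$ is the sum of the residues of $\mathbf M(u)u^{-N-1}$ at the points $w^{-\bc}$, and it is holomorphic on $\Omega$. Where the $w^\bc$ are distinct,
\[
M_N^\flat=\sum_{\bc\text{ even}}C_\bc\,w^{N\bc}.
\]
The $C_\bc$ are meromorphic on $\Omega$, independent of $N$, and uniquely determined by \eqref{flat}.

Fix an even $m\ge0$. Consider the region where $|x_i|$ is close to $3/2$ for $i\le m$, the other $|x_i|$ and all $|y_j|$ are close to $2/3$, and $|v|$ is close to $1$. There $|w^{\bc_m}|$ exceeds every other $|w^\bc|$, so $w^{-N\bc_m}M_N\to C_{\bc_m}$ locally uniformly. The Laurent coefficients of $C_{\bc_m}$ are therefore the limits of $M_N(N\bc_m+\be)$.

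For $m\ge2$ these limits vanish, by Proposition~\ref{extra}. For $m=0$ and $N>n$, only $F=G$ contributes to \eqref{orth}, so the limits are the coefficients of \eqref{diag}. Thus $C_{\bc_0}=\mathcal D$, and $C_{\bc_m}=0$ for $m\ge2$.

The functional equation $Z_{\bar U}(y)=(-y)^N\det\bar U\cdot Z_U(1/y)$ shows that $(y_1\cdots y_{k+1})^{-N}M_N$ is symmetric in the $2k+1$ variables $x_i$, $1/y_j$. The monomials $w^\bc/(y_1\cdots y_{k+1})$ with a given $r$ are $v^r$ times the products of $k+1+r$ distinct variables from this list. They form one orbit, which contains the monomial of $\bc_r$. By uniqueness, the $C_\bc$ are permuted in the same way. So $C_\bc=0$ when $r\ge2$, and $C_\bc=\mathcal D^{S,T}$ when $w^\bc=x_Sy_T$. \qed

\subsection{An expression for the sum over zeros}
For $x,y\in\mathbb C^k$ put
\[
\Sigma(U;x,y)=\sum_{l=1}^N\prod_{i=1}^kZ_U(x_i\bar\theta_l)Z_{\bar U}(y_i\theta_l).
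\]
If $\Pi_r$ is the part of $\prod_{i\le k}Z_U(x_i)Z_{\bar U}(y_i)$ of degree $r$ in $U$, then $\Sigma=\sum_{r\in\mathbb Z}\Pi_r\tr U^{-r}$. The identity
\[
v\frac{\partial}{\partial v}\frac{Z_{\bar U}(y_{k+1})}{Z_{\bar U}(v)}\Big|_{y_{k+1}=v}=\sum_{r\ge1}v^r\tr U^{-r}
\]
expresses the terms with $r\ge1$ through $\partial_v\Pi$. The terms with $r\le-1$ arise on exchanging $U$ with $\bar U$ and $x$ with $y$. Since $\mathcal F_N$ is closed under conjugation,
\begin{multline}\label{sumzeros}
\langle\Sigma(\Theta_\chi;x,y)\rangle=NM_N(x,(y,1),1)\\+\partial_vM_N(x,(y,1),1)+\partial_vM_N(y,(x,1),1).
\end{multline}
The same identity holds for Haar averages. The zeros satisfy $q^{1/2-\rho}=\bar\theta_l$, so
\begin{equation}\label{deriv}
\sum_\rho|L'(\rho,\chi)|^{2k}=(\log q)^{2k}\Big(\prod_{i=1}^k\partial_{x_i}\partial_{y_i}\Big)\Sigma(\Theta_\chi;x,y)\Big|_{x=y=(1,\dots,1)} .
\end{equation}

\subsection{Proof of Theorems~\ref{main} and~\ref{shifted}}
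In Theorem~\ref{ratio} put $x_i=e^{\alpha_i/N}$, $y_j=e^{\beta_j/N}$ and $v=e^{\delta/N}$. Let $\alpha_i,\beta_j,\delta$ run over circles about $0$ with fixed distinct radii. In each $\mathcal Z^{S,T}$, the $k$ factors of the numerator are $O(1/N)$ and the $k(k+1)$ factors of the denominator are $\gg1/N$. Also $\mathcal A^{S,T}=a_k+O(1/N)$. Comparing with \eqref{CUE},
\[
M_N=a_k\int_{U(N)}\Pi\,dU+O(N^{k^2-1}).
\]
By the maximum principle this holds for all bounded $\alpha,\beta,\delta$. Cauchy's estimate and \eqref{sumzeros} then give
\begin{equation}\label{final}
\langle\Sigma(\Theta_\chi;x,y)\rangle=a_k\int_{U(N)}\Sigma(U;x,y)\,dU+O(N^{k^2})
\end{equation}
in the same range. Theorem~\ref{shifted} is the case $x_i=\bar y_i=e^{-2\pi i\alpha/N}$.

Now let $\mathbf 1$ be the point where all variables equal $1$. By Proposition~\ref{rec}, any derivative of $\mathbf M(u)$ in $x,y,v$, evaluated at $\mathbf 1$, has no pole in $|u|<2\lambda$ other than $u=1$. So the corresponding derivative of $M_N$ is a polynomial in $N$ plus $O(\lambda^{-N})$. With \eqref{sumzeros} and \eqref{deriv}, this proves the formula of Theorem~\ref{main} for some polynomial $Q_k$.

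To find its leading term, we differentiate \eqref{final} by Cauchy's estimate:
\[
Q_k(N)=a_k\int_{U(N)}\sum_{l=1}^N|Z_U'(\bar\theta_l)|^{2k}dU+O(N^{k^2+2k}).
\]
Hughes, Keating and O'Connell \cite{HKO} showed that this integral equals
\[
\frac{\mathsf G(k+2)^2}{\mathsf G(2k+3)}\cdot\frac{\mathsf G(N+2k+2)\mathsf G(N)}{\mathsf G(N+k+1)^2}\sim\frac{\mathsf G(k+2)^2}{\mathsf G(2k+3)}N^{(k+1)^2}.
\]
This gives the degree and the leading coefficient of $Q_k$. \qed

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem{Bo} E. Bombieri, \emph{On exponential sums in finite fields, II}, Invent. Math. 47 (1978).

\bibitem{Br} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

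\bibitem{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).

\bibitem{CFZ} J. B. Conrey, D. W. Farmer and M. R. Zirnbauer, \emph{Autocorrelation of ratios of $L$-functions}, Commun. Number Theory Phys. 2 (2008).

\bibitem{CFS} J. B. Conrey, P. J. Forrester and N. C. Snaith, \emph{Averages of ratios of characteristic polynomials for the compact classical groups}, Int. Math. Res. Not. (2005).

\bibitem{CS} J. B. Conrey and N. C. Snaith, \emph{Applications of the $L$-functions ratios conjectures}, Proc. London Math. Soc. 94 (2007).

\bibitem{De} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{EVW} J. S. Ellenberg, A. Venkatesh and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).

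\bibitem{Ge} E. Getzler, \emph{Resolving mixed Hodge modules on configuration spaces}, Duke Math. J. 96 (1999).

\bibitem{Go1} S. M. Gonek, \emph{Mean values of the Riemann zeta-function and its derivatives}, Invent. Math. 75 (1984).

\bibitem{Go2} S. M. Gonek, \emph{On negative moments of the Riemann zeta-function}, Mathematika 36 (1989).

\bibitem{GWX} H. Gou, V. Y. Wang and M. W. Xu, \emph{Landau's problems through ratios of $L$-functions}, arXiv:2611.18825.

\bibitem{HM} D. R. Hast and V. Matei, \emph{Higher moments of arithmetic functions in short intervals: a geometric perspective}, Int. Math. Res. Not. (2019).

\bibitem{He} D. A. Hejhal, \emph{On the distribution of $\log|\zeta'(\frac12+it)|$}, in Number Theory, Trace Formulas and Discrete Groups, Academic Press, 1989.

\bibitem{Hu} C. P. Hughes, \emph{Random matrix theory and discrete moments of the Riemann zeta function}, J. Phys. A 36 (2003).

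\bibitem{HKO} C. P. Hughes, J. P. Keating and N. O'Connell, \emph{Random matrix theory and the derivative of the Riemann zeta function}, Proc. R. Soc. Lond. A 456 (2000).

\bibitem{Il} L. Illusie, \emph{Autour du th\'eor\`eme de monodromie locale}, Ast\'erisque 223 (1994).

\bibitem{Ka} N. M. Katz, \emph{Witt vectors and a question of Keating and Rudnick}, Int. Math. Res. Not. (2013).

\bibitem{KRRR} J. P. Keating, B. Rodgers, E. Roditty-Gershon and Z. Rudnick, \emph{Sums of divisor functions in $\fq[t]$ and matrix integrals}, Math. Z. 288 (2018).

\bibitem{Ki} S. Kirila, \emph{An upper bound for discrete moments of the derivative of the Riemann zeta-function}, Mathematika 66 (2020).

\bibitem{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem{MN} M. B. Milinovich and N. Ng, \emph{Lower bounds for moments of $\zeta'(\rho)$}, Int. Math. Res. Not. (2014).

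\bibitem{MPPRW} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{Ng} N. Ng, \emph{The fourth moment of $\zeta'(\rho)$}, Duke Math. J. 125 (2004).

\bibitem{Pe} D. Petersen, \emph{A spectral sequence for stratified spaces and configuration spaces of points}, Geom. Topol. 21 (2017).

\bibitem{Sa1} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).

\bibitem{Sa2} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, Duke Math. J. 170 (2021).

\bibitem{Wa} V. Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.

\end{thebibliography}

\end{document}
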